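\documentclass[twoside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Ucal}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sbb}{{\mathbb S}}
\newcommand{\Ex}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\newcommand{\iprod}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
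\DeclareMathOperator{\PU}{PU}

\title[The spectral function of finite homogeneous spaces]
{The spectral function of finite homogeneous spaces via a polynomial Jordan theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectrum of a finite vertex-transitive graph below $\lambda$
whenever the number of eigenvalues there is at most a small fixed power of
$1/\lambda$. The eigenvalues and the spectral function are then those of a flat
torus, up to a power-saving error. The hypothesis follows from a lower bound on
the volume of one ball. We also prove that if the generators of a nontrivial
finite irreducible subgroup of $\mathrm U(m)$ move some unit vector by at most
$\delta$, then the group has a nontrivial element within $(2m)^C\delta$ of the
identity. Arguments based on Jordan's theorem lose a factorial in $m$.
\end{abstract}

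\maketitle

\section{Introduction}

On a homogeneous space, the volume of balls bounds the number of small
eigenvalues of the Laplacian. Lyons and Oveis Gharan \cite{LOG} obtained such
bounds for transitive graphs by means of spectral embeddings, and Judge and
Lyons \cite{JL} did so for Riemannian manifolds. These bounds do not say what
the eigenvalues and eigenfunctions are. In the present paper, we answer that
question for all finite homogeneous spaces, in the range where the number of
eigenvalues is polynomially bounded.

Let $X$ be a finite connected graph, and let $G$ be a group of automorphisms
that is transitive on its vertices. Give $X$ the uniform probability measure,
and put $\Delta f(x):=\sum_{y\sim x}\bigl(f(x)-f(y)\bigr)$. List the eigenvalues
of $\Delta$ with multiplicity as $0=\lambda_0(X)<\lambda_1(X)\le\cdots$. Let
$\Hcal_\lambda$ be the span of the complex eigenfunctions with eigenvalue at most
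$\lambda$. Its dimension is the \dfn{counting function}, $N(\lambda)$, and the
kernel of the orthogonal projection onto it is the \dfn{spectral function},
$e_\lambda(x,y)$. The letter $C$ will denote absolute constants. In particular,
they depend on neither the size nor the degree of $X$. Our main result is the
following.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Let $\lambda>0$, and
suppose that
\[
\eps~:=~\bigl(2N(\lambda)\bigr)^C\sqrt\lambda~\le~1\,.
\]
Then there are a flat torus $T$, an isometric action of $G$ on $T$, and an
equivariant map $\Phi\colon X\to T$ such that:
\begin{enumerate}
\item[(i)] $|\lambda_k(T)-\lambda_k(X)|\le\eps\lambda_k(X)$ for $0\le k<N(\lambda)$;
\item[(ii)] for some set $\Omega$ of $N(\lambda)$ characters of $T$, which contains
all those with eigenvalue less than $(1-\eps)\lambda$ and none with eigenvalue
greater than $(1+\eps)\lambda$,
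\[
\Bigl|\,e_\lambda(x,y)-\sum_{\chi\in\Omega}\chi\bigl(\Phi(x)-\Phi(y)\bigr)\Bigr|~\le~\eps
\qquad\text{for all }x,y\in X\,;
\]
\item[(iii)] every point of $T$ is within distance $\eps/\sqrt\lambda$ of $\Phi(X)$.
\end{enumerate}
\end{thm}

If $N(\lambda)=1$, then $T$ is a point. In general, the theorem reduces the
computation of $N(\lambda)$ to counting lattice points in a Euclidean ball, and
so it may be regarded as a Weyl law for finite homogeneous spaces. Finiteness is
essential: a large round sphere has small eigenvalues of bounded multiplicity.

Denote by $V(r)$ the number of vertices in a closed ball of radius $r$. The
argument of \cite{LOG,JL}, which we recall in \S\ref{sec:prelim}, gives
\begin{equation}\label{eq:JL}
N(\lambda)~\le~\frac{2|X|}{V(r)}\qquad\text{for }\lambda\le\frac1{4r^2}\,.
\end{equation}
Thus, the hypothesis of Theorem \ref{thm:main} can be read from one ball.

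\begin{coro}\label{coro:volume}
Let $K:=|X|/V(r)$, and let $C$ be as in Theorem \ref{thm:main}. If
$r\ge(4K)^{2C}$, then the conclusions of that theorem hold for every
$\lambda\in(0,1/4r^2]$, with $\eps\le\lambda^{1/4}$.
\end{coro}

The classical reason that tori arise from finite groups is Jordan's theorem: a
finite subgroup of $\mathrm U(m)$ has an abelian normal subgroup whose index is
bounded in terms of $m$. For large $m$, the best possible bound is $(m+1)!$
\cite{Collins}, which is far too large for Theorem \ref{thm:main}. Our second
result says that the effect of this subgroup on almost invariant vectors is
nevertheless felt at a polynomial scale. We use the operator norm on
$\mathrm U(m)$.

\begin{thm}\label{thm:linear}
Let $G\ne\{1\}$ be a finite irreducible subgroup of $\mathrm U(m)$ generated by a
set $S$. If some unit vector $v$ satisfies $\norm{sv-v}\le\delta$ for all
$s\in S$, then there is $g\in G$ with
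\[
0~<~\norm{g-1}~\le~(2m)^C\delta\,.
\]
\end{thm}

This is optimal apart from the value of $C$; see \S\ref{sec:examples}.

Li \cite{Li} bounded the first eigenvalue of a homogeneous space from below in
terms of the diameter. Theorem \ref{thm:linear} yields a lower bound in terms of
multiplicity. Let $a(G)$ be the largest exponent of an abelian normal subgroup
of a quotient of $G$. For example, $a(G)=1$ if $G$ is simple and nonabelian.

\begin{coro}\label{coro:mult}
If $\lambda>0$ is an eigenvalue of $X$ of multiplicity $m$, then
\[
\lambda~\ge~a(G)^{-2}(2m)^{-C}\,.
\]
The same holds for the eigenvalues of a connected finite normal cover, with deck
group $G$, of a closed Riemannian manifold $M_0$, up to a positive factor that
depends only on $M_0$.
\end{coro}

It also gives a structural conclusion from volume alone.

\begin{coro}\label{coro:cyclic}
Let $r$ be a positive integer and $K:=|X|/V(r)$. If the diameter of $X$ is at
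least $6r$, then a subgroup of $G$ of index at most $8K^3$ maps onto a cyclic
group of order at least $r/(2K)^C$.
\end{coro}

That limits of finite homogeneous spaces are tori is a theme that begins with
Turing \cite{Turing}; see Benjamini, Finucane, and Tessera \cite{BFT} and
Gelander \cite{Gelander}. Lee and Makarychev \cite{LM} bounded the multiplicity
of $\lambda_1$ on a Cayley graph by means of its doubling constant, and then used
Jordan's theorem to find a large cyclic quotient of a subgroup of bounded index.
Cyclic quotients of this kind were obtained for graphs of large diameter by
Breuillard and Tointon \cite{BT} and by Tessera and Tointon \cite{TT}. Their
proofs rest on the structure theorem for approximate groups \cite{BGT}, for which
quasipolynomial bounds have recently appeared \cite{QS,CM}. The structure theorem
applies to balls that occupy an arbitrarily small part of $X$, whereas our
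corollaries need $K$ to be at most a power of $r$. In return, our bounds are
polynomial and Theorem \ref{thm:main} identifies the spectrum itself. For
monomial groups, the use of linear characters to describe balls is due to Sanders
\cite{Sanders}.

Our results have two limitations. They depend on the classification of finite
simple groups, and although the exponent $C$ can be computed from the proofs, we
do not know its best value.

The argument runs as follows. We first show that every $m$-dimensional
representation of a finite group has a nonzero subspace $W$ and a spanning set of
$\End(W)$ of size $m^{O(1)}$ that are both preserved by a subgroup $H$ of index
$m^{O(1)}$. A permutation representation of polynomial degree has a polynomial
spectral gap. Hence, if $w\in W$ is almost invariant, then the projection onto
$\C w$ is close to an operator that commutes with $H$, and so $H$ preserves a
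line. The spectral embedding supplies such a vector $w$. We conclude that each
eigenspace under consideration is spanned by Bloch waves whose period cell has
polynomial size. The phases of these waves generate a lattice of harmonic forms,
and $T$ is its dual torus.

In \S\ref{sec:prelim}, we collect the facts that we need about spectral
embeddings. In \S\ref{sec:markings}, we prove the theorem on representations just
described. Bloch waves are constructed in \S\ref{sec:bloch}, and Theorem
\ref{thm:main} is proved in \S\ref{sec:torus}. In \S\ref{sec:short}, we prove
Theorem \ref{thm:linear} and its corollaries. In \S\ref{sec:compare}, we compare
our method with the classical one, and \S\ref{sec:examples} contains examples.
Appendix \ref{sec:appendix} treats the alternating groups.

\section{Spectral embeddings of transitive graphs}\label{sec:prelim}

Write $\Ex$ for the average over $X$. A \dfn{form} is an antisymmetric function
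$\omega$ on ordered pairs of adjacent vertices. Put
\[
|\omega|^2(x)~:=~\frac12\sum_{y\sim x}|\omega(x,y)|^2\,,\qquad
\norm\omega^2~:=~\Ex|\omega|^2\,.
\]
For a function $f$, let $df(x,y):=f(y)-f(x)$, so that
$\norm{df}^2=\iprod{\Delta f,f}$. A form $\omega$ is \dfn{harmonic} if
$\sum_{y\sim x}\omega(x,y)=0$ for each $x$, that is, if it is orthogonal to every
$df$. The group $G$ acts unitarily on functions and on forms, and this action
commutes with $d$ and $\Delta$.

\begin{lem}\label{lem:sup}
If $\alpha$ lies in a $k$-dimensional $G$-invariant space of functions or of
forms, then $|\alpha|^2(x)\le k\norm\alpha^2$ for every $x\in X$.
\end{lem}

\begin{proof}
For an orthonormal basis $(\alpha_j)$, the function $\sum_j|\alpha_j|^2$ does not
depend on the basis. It is therefore $G$-invariant, and so it equals $k$
everywhere. Now use the Cauchy--Schwarz inequality.
\end{proof}

Let $\Hcal$ be a $G$-invariant space of functions of dimension $m$. Its
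\dfn{spectral embedding} is the map $x\mapsto F_x\in\Hcal$ defined by
$f(x)=\iprod{f,F_x}$ for $f\in\Hcal$. We have $F_{gx}=gF_x$ and
$\norm{F_x}^2=m$. If $\Hcal\subseteq\Hcal_\lambda$, then Lemma \ref{lem:sup}
applied to $d\Hcal$ gives
\begin{equation}\label{eq:lip}
\norm{F_x-F_y}~\le~\sqrt{2m\lambda}\,\dist(x,y)\,.
\end{equation}
For $\Hcal=\Hcal_\lambda$, it follows that
$|e_\lambda(x,y)|\ge m\bigl(1-\lambda\dist(x,y)^2\bigr)$. Since the average of
$|e_\lambda(x,y)|^2$ over $y$ is $m$, we obtain
$m\ge\frac9{16}m^2V(r)/|X|$ when $\lambda r^2\le1/4$. This proves \eqref{eq:JL}.

Fix a vertex $o$. Since $X$ is connected, $G$ is generated by the elements $s$
with $\dist(o,so)\le1$. By \eqref{eq:lip}, these satisfy
\begin{equation}\label{eq:almost}
\norm{sF_o-F_o}~\le~\sqrt{2\lambda}\,\norm{F_o}\,.
\end{equation}
The following elementary lemma limits the occurrence of such vectors.

\begin{lem}\label{lem:perm}
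Let a finite group generated by a set $S$ act unitarily on a space that is
spanned by an invariant set of at most $k$ vectors. Let $\bar v$ denote the
average of $v$ over the group. Then
\[
\norm{v-\bar v}~\le~k^{3/2}\max_{s\in S}\norm{sv-v}\,.
\]
\end{lem}

\begin{proof}
The representation is a quotient of a permutation representation $\ell^2(I)$ with
$|I|\le k$, and so it is unitarily equivalent to a subrepresentation of
$\ell^2(I)$. Let $\delta$ be the maximum above. Two points in the same orbit of
$I$ are joined by fewer than $k$ steps from $S\cup S^{-1}$, and each step changes
the coordinate of $v$ by at most $\delta$. Thus each coordinate of $v-\bar v$ has
modulus at most $k\delta$.
\end{proof}

\section{Markings for finite linear groups}\label{sec:markings}

In this section, $Y$ is a complex Hilbert space of dimension $m$, and $G$ is a
finite subgroup of the projective unitary group $\PU(Y)$. For $Q\le G$, we write
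$\widetilde Q$ for the preimage of $Q$ in $\mathrm U(Y)$. For a subspace $W$, we
regard $\End(W)$ as a subspace of $\End(Y)$ by extending operators by zero on
$W^\perp$.

\begin{defn}
A \dfn{marking} is a finite set $\Ecal\subset\End(Y)$ whose span is $\End(W)$ for
some subspace $W\ne0$. The group $G$ acts on markings by conjugation. Let
$\kappa(G)$ be the minimum, over all markings $\Ecal$, of $|\Ecal|$ times the
number of markings in the $G$-orbit of $\Ecal$.
\end{defn}

The projection onto a line forms a marking by itself. Hence $\kappa(G)$ is at
most the size of any orbit of lines, and in particular $\kappa(G)\le|G|$. Also,
$\kappa(G)\le[G:H]\,\kappa(H)$ for $H\le G$.

\begin{thm}\label{thm:marking}
There is a constant $C_0\ge3$ such that $\kappa(G)\le m^{C_0}$ for every finite
$G\le\PU(Y)$.
\end{thm}

We begin with two lemmas from Clifford theory. Let $Q$ be a normal subgroup of
$G$. An isotypic component of $Y$ for $\widetilde Q$ has the form
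$Y_1\otimes Y_2$, where $\widetilde Q$ acts irreducibly on $Y_1$ and trivially on
$Y_2$. The stabilizer in $G$ of this component normalizes $\End(Y_1)\otimes1$, so
it acts on the component through a subgroup of $\PU(Y_1)\times\PU(Y_2)$. Let
$G_1$ and $G_2$ be the two projections of that subgroup, let $m_i:=\dim Y_i$, and
let $t$ be the number of $G$-translates of the component. The image of $Q$ in
$G_1$ is normal and irreducible.

\begin{lem}\label{lem:clifford}
We have $tm_1m_2\le m$ and $\kappa(G)\le t\,\kappa(G_1)\,\kappa(G_2)$. If
$Q\ne\{1\}$, then $m_2<m$.
\end{lem}

\begin{proof}
The translates are isotypic components, hence mutually orthogonal. If $\Ecal_i$
is a marking in $Y_i$, then $\{A_1\otimes A_2:A_i\in\Ecal_i\}$ is a marking in
$Y$. Its orbit has size at most $t$ times the product of the sizes of the orbits
of $\Ecal_1$ and $\Ecal_2$. Finally, $m_2=m$ means that $\widetilde Q$ consists
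of scalars.
\end{proof}

\begin{lem}\label{lem:nilpotent}
If $G$ has an irreducible nilpotent normal subgroup $Q$, then $\kappa(G)\le m^3$.
\end{lem}

\begin{proof}
Suppose first that $Q$ is abelian. If $A\in\widetilde Q$ is not scalar, then by
irreducibility there is $B\in\widetilde Q$ with $BAB^{-1}=zA$ for a scalar
$z\ne1$, and so $A$ has trace zero. Thus lifts of distinct elements of $Q$ are
orthogonal in $\End(Y)$, whence $|Q|\le m^2$. The set
$\widetilde Q\cap\mathrm{SU}(Y)$ has $m|Q|\le m^3$ elements, is $G$-invariant,
and spans $\End(Y)$ by Burnside's theorem.

In general, we use induction on $m$. If $m>1$, then the center $Z$ of $Q$ is a
nontrivial normal subgroup of $G$. Apply Lemma \ref{lem:clifford} to $Z$. The
abelian case gives $\kappa(G_1)\le m_1^3$. By Clifford's theorem, the stabilizer
in $Q$ of the component $Y_1\otimes Y_2$ acts irreducibly on it, and therefore
also on $Y_2$. Its image in $G_2$ is nilpotent and normal, so
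$\kappa(G_2)\le m_2^3$ by induction. Hence $\kappa(G)\le tm_1^3m_2^3\le m^3$.
\end{proof}

Besides the classification of finite simple groups, we use the theorem of
Landazuri and Seitz \cite{LS} in the following form: there is $c_0>0$ such that
every nontrivial complex projective representation of a finite simple group of
Lie type of rank $\ell$ over $\mathbb F_q$ has dimension at least $q^{c_0\ell}$.

\begin{proof}[Proof of Theorem \ref{thm:marking}]
We use induction on $m$. The lower bounds imposed on $C_0$ below do not depend on
$m$. We may assume that $G\ne\{1\}$, so that $m\ge2$. Let $\Gamma$ be a minimal
normal subgroup of $G$, and apply Lemma \ref{lem:clifford} to $\Gamma$. If
$m_1<m$, then $\kappa(G)\le t(m_1m_2)^{C_0}\le m^{C_0}$. Thus, we may assume that
$\Gamma$ is irreducible. By Lemma \ref{lem:nilpotent}, we may also assume that it
is nonabelian.

Then $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ for nonabelian simple groups
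$\Gamma_i$ that $G$ permutes transitively. If $g\in G$ centralizes $\Gamma_i$,
then taking commutators of lifts with a lift of $g$ defines a linear character of
$\Gamma_i$, which must be trivial. Hence the algebras $\Acal_i$ spanned by the
groups $\widetilde\Gamma_i$ commute with one another. They generate $\End(Y)$, so
$Y=Y_1\otimes\cdots\otimes Y_k$ with $\Acal_i=\End(Y_i)$ and
$\dim Y_i=m^{1/k}$.

Suppose that $k>1$. Let $G_1\le\PU(Y_1)$ be the group induced by the normalizer
of $\Gamma_1$. Choose a marking $\Ecal\subset\Acal_1$ that attains $\kappa(G_1)$,
and let $j$ be the size of its $G_1$-orbit. Each $\Acal_i$ contains exactly $j$
conjugates of $\Ecal$ under $G$. Choosing one conjugate in each factor and taking
their tensor product gives a family of at most $j^k$ markings in $Y$. This family
is $G$-invariant, and each of its members has at most $|\Ecal|^k$ elements.
Therefore $\kappa(G)\le\kappa(G_1)^k\le m^{C_0}$.

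It remains to consider simple $\Gamma$. By the remark on commutators and Schur's
lemma, the centralizer of $\Gamma$ is trivial, so $G\le\Aut\Gamma$. There are
three cases.

\smallskip
\emph{Case 1: $\Gamma$ is sporadic, alternating of degree less than $8$, or of
Lie type and rank less than $20$.} Here $\kappa(G)\le|\Aut\Gamma|\le m^{C_0}$ if
$C_0$ is large. For any finite list of groups, this holds because $m\ge2$. For
groups of Lie type, it holds because $|\Aut\Gamma|\le q^C$ and $m\ge q^{c_0}$.

\smallskip
\emph{Case 2: $\Gamma$ is alternating of degree at least $8$.} Then
$\kappa(G)\le2\kappa(\Gamma)\le m^{C_0}$ for large $C_0$ by Proposition
\ref{prop:alt}.

\smallskip
\emph{Case 3: $\Gamma$ is a classical group of rank $\ell\ge20$ over
$\mathbb F_q$.} Let $P\le\Gamma$ be the stabilizer of a singular line in the
natural module (any line, in the linear case). Let $Q$ be the unipotent radical
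of $P$, and let $L$ be the derived group of a Levi complement. We use the
following standard facts \cite[\S4.1, \S5.1]{KL}: the index of $P$ in
$\Aut\Gamma$ is at most $q^{C\ell}$; the group $Q$ is nilpotent and normal in
$P$; and $L$ is a quasisimple classical group over $\mathbb F_q$ of rank at least
$\ell-2$ that does not centralize $Q$. In particular, every nontrivial projective
representation of $L$, and hence every nontrivial permutation action of $L$, has
degree at least $\mu:=q^{c_0\ell/2}$.

The span of $\widetilde Q$ is a direct sum of full matrix algebras, one for each
isotypic component of $Y$, and $L$ acts nontrivially on it by conjugation. Either
$L$ moves one of the summands, or it preserves them all and acts nontrivially on
one of them. Apply Lemma \ref{lem:clifford} to the normal subgroup $Q$ of $P$ and
the corresponding component. We have $t\ge\mu$ in the first case and $m_1\ge\mu$
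in the second. By Lemma \ref{lem:nilpotent} and induction,
\[
\kappa(G)~\le~q^{C\ell}\,t\,m_1^3\,m_2^{C_0}
~\le~q^{C\ell}\,(tm_1)^{3-C_0}\,m^{C_0}
~\le~q^{C\ell}\,\mu^{3-C_0}\,m^{C_0}\,.
\]
This is at most $m^{C_0}$ once $C_0\ge3+2C/c_0$.
\end{proof}

\section{Bloch waves}\label{sec:bloch}

We return to the graph $X$ and its group $G$. From now until the end of the proof
of Proposition \ref{prop:short}, fix a subspace $\Hcal\subseteq\Hcal_\lambda$ of
dimension $m\ge1$ that is invariant under both $G$ and $\Delta$. We write
$O^*(B)$ for a quantity of modulus at most $(2m)^CB$; for functions on $X$, the
bound is uniform. We assume that
\begin{equation}\label{eq:standing}
\lambda~\le~(2m)^{-C_1}\,.
\end{equation}
The constants in the $O^*$ terms will not depend on $C_1$. We take $C_1$ so large
that each of the finitely many terms $O^*(\sqrt\lambda)$ below is less than
$1/10$.

\begin{prop}\label{prop:bloch}
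Let $Y\subseteq\Hcal$ be a nonzero $G$-invariant subspace. Then some subgroup
$H\le G$ of index at most $m^{C_0}$ preserves a line in $Y$.
\end{prop}

\begin{proof}
Theorem \ref{thm:marking} provides a subspace $W\ne0$ of $Y$, a spanning set
$\Ecal$ of $\End(W)$, and a subgroup $H$ of index $j$ that preserves both, with
$j|\Ecal|\le m^{C_0}$. Let $F$ be the spectral embedding of $Y$, and let $\Pi$ be
the projection onto $W$. Since the average of $\norm{\Pi F_x}^2$ is $\dim W$,
there is $x$ with $\norm{\Pi F_x}\ge1$. Put $w:=\Pi F_x/\norm{\Pi F_x}$.

The group $H$ has at most $j$ orbits on $X$, so every vertex is within distance
$j-1$ of $Hx$. It follows that $H$ is generated by its elements $h$ with
$\dist(x,hx)<2j$. Since $H$ commutes with $\Pi$, these satisfy
$\norm{hw-w}=O^*(\sqrt\lambda)$ by \eqref{eq:lip}.

Let $A\in\End(W)$ be the projection onto $\C w$. Conjugation by each of these
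generators moves $A$ by $O^*(\sqrt\lambda)$ in the Hilbert--Schmidt norm. By
Lemma \ref{lem:perm}, the average $\bar A$ of the $H$-conjugates of $A$ satisfies
$\norm{A-\bar A}=O^*(\sqrt\lambda)<1/2$. Hence the self-adjoint operator $\bar A$
has exactly one eigenvalue greater than $1/2$, counted with multiplicity. Since
$\bar A$ commutes with $H$, the corresponding line is $H$-invariant.
\end{proof}

Write $\Hcal$ as an orthogonal sum of irreducible $G$-spaces $Y_i$, each
contained in an eigenspace of $\Delta$. In each $Y_i$, choose a unit vector $f_i$
on the line given by Proposition \ref{prop:bloch}. Let $\Bcal$ be the set of all
$G$-translates of the functions $f_i$. We call its elements \dfn{Bloch waves}.
They lie on $O^*(1)$ lines.

\begin{lem}\label{lem:phase}
To each $f\in\Bcal$, with eigenvalue $\nu$, one can assign a real harmonic form
$\omega_f$ and a function $\psi_f$ of modulus one such that
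\[
\psi_f(y)=e^{i\omega_f(x,y)}\psi_f(x)\ \text{ for }x\sim y\,,\qquad
\norm{\omega_f}=O^*(\sqrt\nu)\,,\qquad f=\psi_f+O^*(\sqrt\nu)\,.
\]
The assignment is $G$-equivariant, and $\omega_f$ depends only on the line
$\C f$.
\end{lem}

\begin{proof}
Let $H$ be the stabilizer of $\C f$ and $j=O^*(1)$ its index. Each $H$-orbit has
measure at least $1/j$ and comes within distance $j$ of every vertex. The
function $|f|$ is $H$-invariant, has mean square $1$, and changes by at most
$\sqrt{2m\nu}$ along an edge by \eqref{eq:lip}. Hence $|f|=1+O^*(\sqrt\nu)$.

Let $\theta(x,y)$ be the principal argument of $f(y)/f(x)$ for $x\sim y$. This is
an $H$-invariant form with $|\theta(x,y)|\le C|df(x,y)|$, so
$\norm\theta\le C\sqrt\nu$. There is a unique decomposition
$\theta=\omega_f+du$ with $\omega_f$ harmonic and $\Ex u=0$. It is orthogonal,
and by uniqueness, $u$ is $H$-invariant. Thus $|du|^2$ is constant on $H$-orbits,
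whence $|du|^2\le j\norm\theta^2$ everywhere, and so $u=O^*(\sqrt\nu)$. Now take
$\psi_f:=e^{-iu}f/|f|$.
\end{proof}

\section{The flat torus}\label{sec:torus}

Let $\Omega:=\{\omega_f:f\in\Bcal\}$. This is a $G$-invariant set of $O^*(1)$
forms. Let $\Lambda$ be the additive group that it generates, let $E$ be its real
span, and put $d:=\dim E$. The sum of a form in $\Lambda$ around any cycle lies
in $2\pi\Z$, and a harmonic form is determined by these sums. Hence $\Lambda$ is
a lattice in the Euclidean space $E$. Define
\[
T~:=~E\big/\{\xi\in E:\iprod{\xi,\omega}\in2\pi\Z\text{ for all }\omega\in\Lambda\}\,.
\]
The characters of $T$ are $\chi_\omega(\xi):=e^{i\iprod{\xi,\omega}}$ for
$\omega\in\Lambda$, and $\chi_\omega$ has eigenvalue $\norm\omega^2$. We identify
$\omega$ with $\chi_\omega$.

For a path $\gamma$ in $X$, define $Z(\gamma)\in E$ by requiring that
$\iprod{Z(\gamma),\omega}$ be the sum of $\omega$ along $\gamma$ for every
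$\omega\in E$. Let $\Phi(x)\in T$ be the class of $Z(\gamma)$, where $\gamma$ is
any path from $o$ to $x$. The group $G$ acts orthogonally on $E$ and preserves
$\Lambda$, and $\Phi(gx)=\Phi(go)+g\Phi(x)$. Thus the maps
$\xi\mapsto\Phi(go)+g\xi$ define an isometric action on $T$ for which $\Phi$ is
equivariant. Put $\psi_\omega:=\chi_\omega\circ\Phi$. For $f\in\Bcal$, the
function $\psi_f$ is a constant multiple of $\psi_{\omega_f}$.

The function $\psi_\omega$ fails to be an approximate eigenfunction because
$|\omega|^2$ need not be constant. The next lemma provides the required
correction.

\begin{lem}\label{lem:corrector}
For $\omega\in E$, let $u_\omega$ be the solution of
$\Delta u_\omega=|\omega|^2-\norm\omega^2$ with mean zero. Then the functions
$|\omega|^2$, $u_\omega$, and $|du_\omega|$ are all $O^*(\norm\omega^2)$.
\end{lem}

\begin{proof}
Lemma \ref{lem:sup} gives $|\omega|^2\le d\norm\omega^2$. The map
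$\omega\mapsto u_\omega$ is quadratic and $G$-equivariant. By polarization, its
values lie in a space $\Ucal$ of functions of mean zero that is spanned by a
$G$-invariant set of at most $k:=|\Omega|^2$ functions.

Suppose that $\Ucal$ has nonzero projection on the eigenspace of $\Delta$ with
eigenvalue $\nu$. This projection is also spanned by an invariant set of at most
$k$ functions, and it has no nonzero $G$-fixed vector. Applying
\eqref{eq:almost} and Lemma \ref{lem:perm} to its spectral embedding, we find
that $1\le k^{3/2}\sqrt{2\nu}$. Consequently, each $u\in\Ucal$ satisfies
\[
\norm u~\le~2k^3\norm{\Delta u}\,,\qquad
\norm{du}^2~=~\iprod{\Delta u,u}~\le~2k^3\norm{\Delta u}^2\,.
\]
The uniform bounds follow from Lemma \ref{lem:sup} applied to $\Ucal$ and
$d\Ucal$.
\end{proof}

\begin{lem}\label{lem:quasi}
Let $\omega\in\Lambda$ with $\norm\omega\le1$, and put
$\phi_\omega:=(1-u_\omega)\psi_\omega$. Then
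\begin{equation}\label{eq:quasi}
\Delta\phi_\omega~=~\norm\omega^2\phi_\omega+O^*(\norm\omega^3)\,.
\end{equation}
If $\omega\ne0$, then $\Ex\psi_\omega=O^*(\norm\omega)$.
\end{lem}

\begin{proof}
Write $u:=u_\omega$. A direct calculation gives
\[
\frac{\Delta\phi_\omega(x)}{\psi_\omega(x)}
~=~\bigl(1-u(x)\bigr)\sum_{y\sim x}\bigl(1-e^{i\omega(x,y)}\bigr)
+\sum_{y\sim x}du(x,y)\,e^{i\omega(x,y)}\,.
\]
Since $\omega$ is harmonic, the first sum is $|\omega|^2(x)+O^*(\norm\omega^3)$.
By the Cauchy--Schwarz inequality, the second differs from $-\Delta u(x)$ by at
most $2|du|(x)\,|\omega|(x)$. Lemma \ref{lem:corrector} now gives
$\Delta\phi_\omega=\norm\omega^2\psi_\omega+O^*(\norm\omega^3)$. This implies
\eqref{eq:quasi}. It also implies the last assertion, because
$\Ex\Delta\phi_\omega=0$.
\end{proof}

\begin{prop}\label{prop:basis}
The space $\Hcal$ has a basis of eigenfunctions $(f_\omega)_{\omega\in\Omega}$,
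with eigenvalues $\nu_\omega$, such that
\[
f_\omega=\psi_\omega+O^*(\sqrt\lambda)\,,\qquad
\norm\omega^2=\nu_\omega\bigl(1+O^*(\sqrt\lambda)\bigr)\,.
\]
Its Gram matrix is $I+O^*(\sqrt\lambda)$.
\end{prop}

\begin{proof}
For each $\omega\in\Omega$, choose $f\in\Bcal$ with $\omega_f=\omega$, and put
$f_\omega:=f/\psi_f(o)$. The first estimate holds by Lemma \ref{lem:phase}. For
distinct $\omega,\omega'\in\Omega$, Lemma \ref{lem:quasi} gives
$\iprod{\psi_\omega,\psi_{\omega'}}=\Ex\psi_{\omega-\omega'}=O^*(\sqrt\lambda)$.
Since $|\Omega|=O^*(1)$, the Gram matrix is within $O^*(\sqrt\lambda)$ of $I$ in
operator norm. In particular, the functions $f_\omega$ are linearly independent.

Suppose that a unit vector $h\in\Hcal$ is orthogonal to all of them. Each
$f\in\Bcal$ is within $O^*(\sqrt\lambda)$ of a multiple of $f_{\omega_f}$, so
$\iprod{h,f}=O^*(\sqrt\lambda)$. Schur's orthogonality relations then give
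\[
1~=~\sum_i\frac{\dim Y_i}{|G|}\sum_{g\in G}|\iprod{h,gf_i}|^2~=~O^*(\lambda)\,,
\]
contrary to \eqref{eq:standing}. Thus we have a basis.

Finally, the inner product of \eqref{eq:quasi} with $f_\omega$ yields
\[
\bigl(\nu_\omega-\norm\omega^2\bigr)\iprod{\phi_\omega,f_\omega}
~=~O^*(\norm\omega^3)~=~O^*(\nu_\omega^{3/2})\,,
\]
and $|\iprod{\phi_\omega,f_\omega}|\ge1/2$.
\end{proof}

\begin{lem}\label{lem:dense}
Every point of $T$ is within distance $O^*(1)$ of $\Phi(X)$.
\end{lem}

\begin{proof}
Let $\xi\in T$ be at distance $R>0$ from $\Phi(X)$. Write $\xi=\Phi(x)+R\omega$
with $x\in X$ and a unit vector $\omega\in E$. For every path $\gamma$ that
starts at $x$, we have $\norm{Z(\gamma)-R\omega}\ge R$, that is,
\begin{equation}\label{eq:touch}
\iprod{Z(\gamma),\omega}~\le~\norm{Z(\gamma)}^2/2R\,.
\end{equation}

Run the continuous-time random walk $(x_t)$ with generator $-\Delta$ from $x$.
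Let $Z_t$ be the value of $Z$ on its path up to time $t$, and put
$A_t:=\iprod{Z_t,\omega}$. Both are martingales, since the forms in $E$ are
harmonic. The proof of Lemma \ref{lem:sup} shows that
$\mathbb E\norm{Z_t}^2=2dt$. As $A_t$ has mean zero, \eqref{eq:touch} gives
$\mathbb E|A_t|\le2dt/R$. Next,
\[
\mathbb EA_t^2~=~2\int_0^t\mathbb E\,|\omega|^2(x_s)\,ds
~=~2t+2u_\omega(x)-2\,\mathbb Eu_\omega(x_t)\,.
\]
Thus $\mathbb EA_\tau^2\ge\tau$ for $\tau:=1+4\max|u_\omega|=O^*(1)$. Finally,
$(a+b)^4-a^4-4a^3b\le8a^2b^2+3b^4$ for real $a$ and $b$, and
$\sum_{z\sim y}\omega(y,z)^2\le2d$ at every vertex $y$. Hence the derivative of
$\mathbb EA_t^4$ is at most $32d^2t+12d^2$, and so
$\mathbb EA_\tau^4\le28d^2\tau^2$. By H\"older's inequality,
\[
\tau^3~\le~(\mathbb EA_\tau^2)^3~\le~(\mathbb E|A_\tau|)^2\,\mathbb EA_\tau^4
~\le~112\,d^4\tau^4/R^2\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
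Take $\Hcal=\Hcal_\lambda$. If the constant in the theorem is large, then
\eqref{eq:standing} holds and each term $O^*(\sqrt\lambda)$ is at most $\eps$.
Part (iii) is Lemma \ref{lem:dense}. By Proposition \ref{prop:basis},
$|\Omega|=N(\lambda)$ and $\norm\omega^2\le(1+\eps)\lambda$ on $\Omega$. Writing
the projection onto $\Hcal_\lambda$ in terms of the basis $(f_\omega)$ and the
inverse of its Gram matrix, we obtain
\[
e_\lambda(x,y)~=~\sum_{\omega\in\Omega}\psi_\omega(x)\overline{\psi_\omega(y)}
+O^*(\sqrt\lambda)\,.
\]

Now let $\omega\in\Lambda\setminus\Omega$ with $\norm\omega^2\le\lambda$. By
Lemma \ref{lem:quasi} applied to $\omega-\omega'$, we have
$\iprod{\phi_\omega,f_{\omega'}}=O^*(\sqrt\lambda)$ for every
$\omega'\in\Omega$. Hence the component of $\phi_\omega$ orthogonal to
$\Hcal_\lambda$ has norm at least $1/2$, and \eqref{eq:quasi} gives
\[
\tfrac12\bigl(\lambda-\norm\omega^2\bigr)
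~\le~\bigl\lVert\Delta\phi_\omega-\norm\omega^2\phi_\omega\bigr\rVert
~=~O^*(\lambda^{3/2})\,.
\]
Thus every character outside $\Omega$ has eigenvalue at least
$(1-\eps)\lambda$. This completes the proof of (ii).

The numbers $\nu_\omega$ are the eigenvalues of $X$ in $[0,\lambda]$, listed with
multiplicity, and $\bigl|\norm\omega^2-\nu_\omega\bigr|\le\eps\nu_\omega$. Since
all the remaining eigenvalues of $T$ are at least $(1-\eps)\lambda$, part (i)
follows on arranging both lists in increasing order.
\end{proof}

\section{Elements close to the identity}\label{sec:short}

We will use two theorems of Minkowski. One is the convex body theorem. The other
implies that a finite subgroup of $\mathrm{GL}_d(\Z)$ has order at most $(2d)!$;
see \cite[Chapter IX]{Newman}.

\begin{prop}\label{prop:short}
If $\Hcal$ contains a nonconstant function, then some $g\in G$ acts on $\Hcal$
with $0<\norm{g-1}=O^*(\sqrt\lambda)$.
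\end{prop}

\begin{proof}
By Proposition \ref{prop:basis}, we have $d\ge1$. Let $A\le T$ be the group of
translations induced by elements of $G$, and let $A'\subset E$ be its preimage,
which is a lattice. The linear parts of the elements of $G$ form a finite group
that preserves $\Lambda$. Therefore the orbit $\Phi(X)$ is a union of at most
$(2d)!\le(4d^2)^d$ cosets of $A$. By Lemma \ref{lem:dense}, the balls of some
radius $R=O^*(1)$ about this orbit cover $T$. Hence the covolume of $A'$ is at
most the volume of a ball of radius $4d^2R$ in $E$. It follows that there is
$\xi\in A'$ with $0<\norm\xi\le8d^2R$.

Let $g\in G$ act on $T$ as translation by $\xi$. For $\omega\in\Omega$, we have
\[
\psi_\omega\circ g~=~e^{i\iprod{\xi,\omega}}\psi_\omega\,,\qquad
\iprod{\xi,\omega}~=~O^*(\sqrt\lambda)\,.
\]
Proposition \ref{prop:basis} now shows that $\norm{g-1}=O^*(\sqrt\lambda)$ on
$\Hcal$. Since $\Omega$ spans $E$, one of the small numbers $\iprod{\xi,\omega}$
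is nonzero. Thus $g$ moves $\psi_f$ for some $f\in\Bcal$. By the equivariance in
Lemma \ref{lem:phase}, it also moves $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
If $m=1$, any nontrivial element of $S$ will do. Otherwise, choose elements of
$S$ one at a time, each of which decreases the dimension of the commutant of
those chosen so far. After fewer than $m^2$ steps, they generate an irreducible
subgroup $G_0$. Let $S_0$ consist of these elements and their inverses, and let
$X$ be the Cayley graph of $G_0$ in which $x\sim xs$ for $s\in S_0$.

The operator $\sum_{s\in S_0}(1-s)=\frac12\sum_{s\in S_0}(1-s)^*(1-s)$ on $\C^m$
has smallest eigenvalue $\lambda\in(0,m^2\delta^2]$. Let $v_0$ be a corresponding
eigenvector. The functions $x\mapsto\iprod{w,xv_0}$, for $w\in\C^m$, form a space
$\Hcal$ of $\lambda$-eigenfunctions on $X$ that is unitarily equivalent to $\C^m$
as a representation of $G_0$. If \eqref{eq:standing} holds, then Proposition
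\ref{prop:short} gives the result. If it fails, then $(2m)^C\delta\ge2$ for large
$C$, and any $g\ne1$ will do.
\end{proof}

For the corollaries, recall the theorem of Frobenius that in a finite subgroup of
$\mathrm U(m)$, the elements with $\norm{g-1}<1/2$ commute with one another
\cite[Chapter 14]{Isaacs}. They therefore generate an abelian normal subgroup.
Also, a unitary operator $g\ne1$ of order $k$ satisfies
$\norm{g-1}\ge2\sin(\pi/k)\ge4/k$.

\begin{proof}[Proof of Corollary \ref{coro:mult}]
By Theorem \ref{thm:linear} and the preceding remarks, if the generators of $G$
move a unit vector by at most $\delta$ in a nontrivial irreducible representation
of dimension at most $m$, then
\begin{equation}\label{eq:kazhdan}
(2m)^C\delta~\ge~1/\bigl(2a(G)\bigr)\,.
\end{equation}
For a graph, apply this to an irreducible subspace of the eigenspace, using
\eqref{eq:almost}.

For a cover of $M_0$, again take an irreducible subspace $Y$ of the eigenspace.
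If $G$ acts trivially on $Y$, then $\lambda\ge\lambda_1(M_0)$. Otherwise, lift the
spectral embedding of $Y$ to an equivariant map $F$ on the universal cover. Fix a
bounded fundamental domain $D$, a finite generating set $S\ni1$ of $\pi_1(M_0)$,
and a bounded smooth connected open set $D'\supset SD$. Scale $F$ so that
$\int_D\norm F^2=1$; then $\int_D|dF|^2=\lambda$. If $v$ is the mean of $F$ over
$D'$, the Poincar\'e inequality gives $\int_{D'}\norm{F-v}^2=O(\lambda)$, with a
constant that depends only on $M_0$. Comparing the integrals over $D$ and $sD$,
we obtain $\norm{sv-v}=O(\sqrt\lambda)$ for $s\in S$. Moreover, $\norm v$ is
bounded below if $\lambda$ is small. Now use \eqref{eq:kazhdan}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cyclic}]
Let $k(x,y):=\max\{2r-\dist(x,y),0\}/b$, where $b$ is chosen so that
$k(x,\cdot)$ has mean $1$. Then $b\ge r/K$, and so $0\le k\le2K$. The operator
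$B$ with kernel $k$ is self-adjoint, commutes with $G$, fixes the constants, and
satisfies $\operatorname{tr}B^2\le2K$.

Let $\theta$ be an eigenvalue of $B$ of largest modulus on the functions of mean
zero. The kernel of the projection onto a $G$-invariant space is bounded by the
dimension of that space. Hence the kernel of $B^3$ is everywhere at least
$1-2K|\theta|$. It vanishes at two vertices at distance $6r$, so
$|\theta|\ge1/2K$. Let $Y$ be an irreducible space of $\theta$-eigenfunctions of
mean zero. Its dimension $m$ is at most $2K/\theta^2\le8K^3$. For a unit vector
$f\in Y$ and $x\sim y$,
\[
|f(x)-f(y)|~\le~|\theta|^{-1}\norm{k(x,\cdot)-k(y,\cdot)}~\le~2K^2/r\,.
\]
Applying Theorem \ref{thm:linear} to the spectral embedding of $Y$, we find
$g\in G$ that acts on $Y$ with $0<\norm{g-1}\le\eta:=(2K)^C/r$.

If $m\eta\ge1/2$, then the trivial cyclic group is large enough once the constant
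in the corollary is large. Otherwise, the image of $g$ lies in an abelian normal
subgroup of the image of $G$. Choose a weight space $W$ of that subgroup on which
$g$ acts by a scalar $z\ne1$. The stabilizer $H$ of $W$ has index at most $m$.
The determinant on $W$ is a character of $H$ whose value $z^{\dim W}$ at $g$ is
different from $1$ and within $m\eta$ of $1$. Its image is therefore cyclic of
order at least $4/(m\eta)$.
\end{proof}

\section{A comparison with the use of Jordan's theorem}\label{sec:compare}

In Proposition \ref{prop:bloch}, one could simply take for $H$ the preimage of
the abelian normal subgroup given by Jordan's theorem. The rest of our argument
would then require $\lambda$ to be smaller than a power of $1/(m+1)!$. In
Corollary \ref{coro:volume}, this would confine $K$ to values below $\log r$.

One could do better by bounding the diameter, rather than the order, of the
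quotient by that subgroup. However, the quotient can be any transitive group of
degree $m$. The bound of Helfgott and Seress \cite{HS} for its diameter is
quasipolynomial in $m$, and the polynomial bound of Eberhard, Maini, Sabatini,
and Tracey \cite{EMST} is conditional on Babai's conjecture. Our argument uses
only the diameters of orbits of polynomial size. Correspondingly, we claim no
bound on the word length of the element in Theorem \ref{thm:linear}.

Several of the ingredients have precedents. The reduction to almost simple groups
in \S\ref{sec:markings} is standard; it is used in \cite{Collins}, and Green
\cite{Green} applied a reduction of this kind to the geometry of orbits. The
argument of Case~3 follows that of \cite{LS}. The principle that small
representations of classical groups come from small tensor powers of the Weil
representation underlies the theory of character levels \cite{GLT}. The virtual
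degrees of Larsen and Shalev \cite{LaSh} give estimates closely related to Lemma
\ref{lem:specht} below. Once Bloch waves are available, the correctors and the
harmonic map in \S\ref{sec:torus} are those of periodic homogenization; compare
Kotani and Sunada \cite{KS}.

\section{Examples}\label{sec:examples}

We now show that the form of Theorem \ref{thm:linear} cannot be improved.

\begin{eg}[Alternating groups]
For $n\ge5$, let $A_n$ act on the vectors in $\C^n$ with sum zero, so that
$m=n-1$. Let $v$ be the unit vector proportional to $(j-\frac{n+1}2)_{j=1}^n$.
The cycles $(j,j+1,j+2)$ generate $A_n$, and each moves $v$ by at most
$9n^{-3/2}$. On the other hand, every nontrivial permutation has an eigenvalue at
distance at least $\sqrt3$ from $1$. Thus a power of $m$ is necessary in Theorem
\ref{thm:linear}, and its exponent is at least $3/2$.
\end{eg}

\begin{eg}[Monomial groups]
Let $G\le\mathrm U(m)$ be generated by the permutation matrices together with
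$\operatorname{diag}(e^{2\pi i/k},1,\dots,1)$, where $k\ge3$. These generators
move the constant unit vector by at most $\delta=2\sin(\pi/k)/\sqrt m$, and the
nontrivial elements closest to the identity are at distance $\sqrt m\,\delta$.
Hence the linear dependence on $\delta$ is correct. For $m\ge5$, the largest
abelian normal subgroup has index $m!$, however small $\delta$ may be.
\end{eg}

\begin{eg}[Reducible groups]
Let $k$ be the product of the primes $p\le n$. Let $G$ be generated by the
diagonal matrix whose entries are $e^{2\pi i/k}$ and the numbers $e^{2\pi i/p}$
for $p\le n$. This group fixes no nonzero vector, and its generator moves the
first basis vector by at most $2\pi/k$, which is exponentially small in $n$.
However, every nontrivial element is at distance at least $4/n$ from the
identity. Thus irreducibility cannot be omitted from Theorem \ref{thm:linear}.
\end{eg}

\appendix
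\section{Symmetric and alternating groups}\label{sec:appendix}

Here we prove the estimate used in Case 2 of Theorem \ref{thm:marking}.

\begin{lem}\label{lem:specht}
There is $n_0$ such that every irreducible representation of a symmetric group,
of dimension $f$, contains a line whose orbit has size at most $n_0!\,f^2$.
\end{lem}

\begin{proof}
We use induction on the degree $n$ of the symmetric group, the case $n\le n_0$
being trivial. Let the representation correspond to a partition $\alpha$ whose
first row has length $k$ and whose columns have lengths
$c_1\ge\cdots\ge c_k$. After tensoring with the sign character if necessary, we
may assume that $c_1\le k$. Let $\beta$ be obtained by deleting the first row. By
Pieri's rule, the restriction to $S_k\times S_{n-k}$ contains the product of the
trivial representation and the representation corresponding to $\beta$. Thus it
suffices to show that $\binom nk\le(f_\alpha/f_\beta)^2$, where $f_\alpha$ and
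$f_\beta$ are the dimensions.

The hook length formula gives
\[
\frac{f_\alpha}{f_\beta}~=~\binom nk\Big/h\,,\qquad
h~:=~\prod_{j=1}^k\Bigl(1+\frac{c_j-1}{k-j+1}\Bigr)\,.
\]
We need $h^2\le\binom nk$. If $k\le n/16$, then $h\le\binom{2k}k\le4^k$, while
$\binom nk\ge16^k$. If $k>n/16$, then $\binom nk\ge(16/15)^{n-k}$, while
Chebyshev's sum inequality gives
\[
\log h~\le~\sum_{j=1}^k\frac{c_j-1}{k-j+1}
~\le~\frac{n-k}k\,(1+\log k)
~\le~(n-k)\,\frac{16(1+\log n)}n\,.
\]
This suffices when $n_0$ is large.
\end{proof}

\begin{prop}\label{prop:alt}
If $\Gamma\le\PU(Y)$ is irreducible and isomorphic to $A_n$ with $n\ge8$, then
$\kappa(\Gamma)\le m^C$, where $m:=\dim Y$.
\end{prop}

\begin{proof}
An irreducible linear representation of $A_n$ of dimension $f$ is a summand of
the restriction of an irreducible representation of $S_n$ of dimension at most
$2f$. Some translate of the line in Lemma \ref{lem:specht} has nonzero projection
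to this summand. Consequently, every linear representation of $A_n$ of dimension
$f\ge1$ has a line whose orbit has size at most $4n_0!\,f^2$. Since $m\ge2$, this
proves the claim if the action on $Y$ lifts to a linear representation.

Otherwise, by Schur's determination of the multiplier of $A_n$, the action lifts
to the preimage of $A_n$ in $\mathrm{Spin}(n)$, with the central involution
acting as $-1$. The preimages of $\lfloor n/5\rfloor$ disjoint copies of $A_5$
commute with one another. They are perfect and contain the central involution, so
none of them preserves a line in $Y$. Hence $m\ge2^{\lfloor n/5\rfloor}$.

Let $\Sbb$ be the spinor module, of dimension $2^{\lfloor n/2\rfloor}$. The signed
products of distinct Clifford generators form a set $\Ecal$ of at most $2^{n+1}$
operators that spans $\End(\Sbb)$ and is invariant under conjugation by $A_n$.
The central involution acts trivially on $\Hom(\Sbb,Y)$, so this space is a linear
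representation of $A_n$. Choose a line $\C\iota$ in it whose orbit has size at
most $4n_0!\,2^nm^2$. The set $\iota\Ecal\iota^*$ spans $\End(\iota\Sbb)$ and is
preserved by the stabilizer of $\C\iota$. Therefore
\[
\kappa(\Gamma)~\le~2^{n+1}\cdot4n_0!\,2^nm^2~\le~m^C\,.\qedhere
\]
\end{proof}

\end{document}
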